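\documentclass[11pt]{article}
\usepackage[cm]{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{conjecture}{Conjecture}[section]
\newcommand{\ddc}{dd^c}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\dto}{\dashrightarrow}

\begin{document}

\centerline{\bf\Large THE K\"AHLER-RICCI FLOW THROUGH COLLAPSING}

\bigskip\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\noindent{\bf Abstract} \ We continue the weak K\"ahler-Ricci flow on an arbitrary compact K\"ahler manifold through all of its singular times, including those at which the dimension drops. One surgery rule covers divisorial contractions, flips and collapsing. The flow becomes extinct if and only if the manifold is rationally connected, with a sharp bound for the extinction time. When the same rule is applied at infinite time, the flow ends at the K\"ahler-Einstein metric on Campana's core. In particular, it ends at a point if and only if the manifold is special.

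\bigskip
{\footnotesize\tableofcontents}

\section{Introduction}\label{s1}

The K\"ahler-Ricci flow is expected to decompose a compact K\"ahler manifold into pieces of positive, zero and negative Ricci curvature. Cao \cite{Cao} proved that it converges to a K\"ahler-Einstein metric when the first Chern class is zero or negative. Tsuji \cite{Ts} and Tian-Zhang \cite{TZ} treated minimal manifolds of general type. For intermediate Kodaira dimension, Song-Tian \cite{ST1,ST2} found a twisted K\"ahler-Einstein limit on the canonical model.

Let $X$ be a compact K\"ahler manifold of dimension $n$, and consider
\begin{equation}\label{krf}
\frac{\partial\omega}{\partial t}=-Ric(\omega),\qquad \omega|_{t=0}=\omega_0 .
\end{equation}
We normalize $\ddc=\frac{\sqrt{-1}}{2\pi}\partial\overline\partial$ and $Ric(\omega)=-\ddc\log\omega^n$, so that $[\omega(t)]=[\omega_0]+tK_X$.

In \cite{ST3}, Song and Tian defined the flow on projective varieties with log terminal singularities and continued it through divisorial contractions and flips. They also proposed a program for the rest of its life \cite[Section 6.2]{ST3}. When the flow collapses the fibres of a Fano fibration, it should be restarted on the base. This should be repeated until the flow exists forever or reaches a point. A conjecture of Tian recorded there predicts that the flow with surgery becomes extinct exactly when $X$ is birational to a Fano variety. Extinction at the first singular time was characterized by Song \cite{So}.

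Much more is now known. Weak flows with rough initial data have been constructed on singular K\"ahler varieties \cite{BG,GLZ} and in big classes \cite{To,Da}. Hacon-Xie \cite{HX} proved that the limiting class at a singular time always defines a contraction. Jian-Song \cite{JS1,JS2} obtained Type I estimates and Gromov-Hausdorff convergence at the first singular time, and Lee-Tosatti-Zhang \cite{LTZ} studied Gromov-Hausdorff limits at infinite time. These works follow the flow at most up to its first collapse. Our purpose is to continue it beyond that point and to determine where it ends.

The base of a collapse is not, by itself, the right space on which to restart. Its singularities may support pluricanonical forms which do not come from $X$, and these can stop the flow even when $X$ is rational (Proposition B.2). The base also forgets the multiple fibres. We correct both defects with an idea from Campana's theory of orbifolds \cite{Ca1}. Let $f:X\dto Y$ be a meromorphic fibration onto a normal K\"ahler variety. Let $\cR_Y$ be the sheaf of graded algebras of meromorphic pluricanonical forms on $Y$ {\it which become holomorphic on $X$}. Then
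$$c:V=\mathrm{Projan}_Y\,\cR_Y\longrightarrow Y$$
is bimeromorphic, and $V$ carries a natural boundary $B$ such that $(V,B)$ is Kawamata log terminal (klt) and $K_V+B$ is $c$-ample. We call $(V,B)$ the {\it transverse modification} of $Y$.

An {\it initial datum} for $X$ is such a fibration together with a closed positive current $\omega_Y$ with bounded potentials in a K\"ahler class on $Y$. The basic example is $(X,\omega_0)$. Our rule is the following.

\begin{quote}
Run the weak flow on the transverse modification $(V,B)$, starting with $c^*\omega_Y$. At the first singular time, contract $V\to Y'$ by the limiting class. Take $Y'$, with the limiting current, as the new initial datum.
\end{quote}

If $V\to Y'$ is an extremal divisorial or flipping contraction, this is the surgery of \cite{ST3}. We say that the flow becomes {\it extinct} if $Y'$ is a point. Precise definitions are given in Sections \ref{s31} and \ref{s41}.

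\bigskip
\noindent{\bf Theorem A.1~} {\it Let $X$ be a compact K\"ahler manifold. Every initial datum for $X$ generates, by the above rule, a unique weak K\"ahler-Ricci flow with surgery $(V_t,B_t,\omega(t))$. It has finitely many singular times, and it either becomes extinct or exists for all $t\geq0$.}

\bigskip
\noindent{\bf Theorem A.2~} {\it Suppose that the flow exists for all time. Let $(V,B)$ be its last pair and let $h:V\to Z$ be the fibration defined by the semi-ample divisor $K_V+B$. Then $\omega(t)/t$ converges in the sense of currents to $h^*\omega_{can}$, where $\omega_{can}$ has bounded potentials and lies in an ample class on $Z$. The limit $(Z,\omega_{can})$ depends only on the bimeromorphic class of the fibration $X\dto V$.}

\bigskip
Next we decide which alternative occurs. The answer is a K\"ahler counterpart of the finite extinction theorems for three-manifolds \cite{Pe,CM}. Recall that $X$ is rationally connected if and only if it contains a very free rational curve, that is, one on which $T_X$ is ample.

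\bigskip
\noindent{\bf Theorem B.1~} {\it The flow with surgery starting with a compact K\"ahler manifold $(X,\omega_0)$ becomes extinct if and only if $X$ is rationally connected.
\begin{enumerate}
\item If it becomes extinct at time $T$, then for every very free rational curve $C$ on $X$,
\begin{equation}\label{extinct}
\int_0^T(\dim V_t+1)\,dt\leq\int_C\omega_0 .
\end{equation}
Equality holds for a line in $\mathbf{CP}^n$.
\item Otherwise its last pair $(V,B)$ has $B=0$, and $V$ is a minimal model, with canonical singularities, of the maximal rationally connected quotient of $X$. The limit $(Z,\omega_{can})$ is independent of $\omega_0$.
\end{enumerate}}

In every dimension $n\geq3$, Krylov \cite{Kr} has found rationally connected manifolds which are not birational to any variety of Fano type. So rational connectedness replaces the Fano condition in the extinction conjecture. The modification of the base cannot be omitted.

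\bigskip
\noindent{\bf Proposition B.2~} {\it There is a rational projective fourfold with a K\"ahler metric whose flow collapses onto a log terminal surface $Y$ with $K_Y\sim_\Q0$. If the flow is restarted on $Y$ itself, it never becomes extinct.}

\bigskip
The limit in Theorem A.2 is again an initial datum for $X$, so the rule applies at infinite time too. Call one application of Theorems A.1 and A.2 a {\it round}. If a round ends with $0<\dim Z<\dim V$, we start a new round with $(Z,\omega_{can})$. Otherwise we stop.

Campana \cite{Ca1} calls $X$ {\it special} if it has no fibration of general type. He showed that every $X$ has a unique fibration, the {\it core}, which has special general fibres and is either constant or of general type. Our main result is that the Ricci flow computes it.

\bigskip
\noindent{\bf Theorem C.1~} {\it Let $(X,\omega_0)$ be any compact K\"ahler manifold of dimension $n\geq1$. The process above stops after at most $n$ rounds, and the composition of all its surgeries and collapses is the core of $X$.
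\begin{enumerate}
\item The flow ends at a point if and only if $X$ is special.
\item Otherwise, in the last round, $\omega(t)/t$ converges to the negative K\"ahler-Einstein current on the log canonical model of the orbifold base of the core.
\end{enumerate}}

Thus any K\"ahler metric exhibits $X$, bimeromorphically, as a tower of log Fano fibrations and log Calabi-Yau fibrations over a point or a negative K\"ahler-Einstein space. The former collapse in finite time and the latter in infinite time. This is a realization by the Ricci flow of Campana's decomposition of the core into orbifold rational quotients and Iitaka fibrations \cite{Ca2}.

Two remarks on the scope of these results are in order. First, as in \cite{ST3}, convergence at singular times is convergence of currents. We do not prove the Gromov-Hausdorff part of the program. Second, we use the K\"ahler minimal model theory of the recent preprints \cite{HX,HW,HL}. The statements about $t\to\infty$ depend on the existence of good minimal models, Theorem \ref{good} below, which in turn rests on a preprint of OpenAI (see the introduction of \cite{HL}). The construction on bounded time intervals, the extinction criterion, the bound (\ref{extinct}) and Proposition B.2 do not use that theorem.

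Section \ref{s2} collects the results that we quote. Section \ref{s3} studies Monge-Amp\`ere flows on klt pairs and their limits, adapting methods of \cite{ST3,BG,GLZ}. Section \ref{s4} constructs the surgery and proves Theorems A.1 and A.2. Theorem B.1, Proposition B.2 and Theorem C.1 are proved in Section \ref{s5}. Section \ref{s6} describes the case of surfaces and the metric problem that remains.

\section{Preliminaries}\label{s2}

A variety is an irreducible normal compact complex space. Boundaries are effective $\Q$-divisors, and classes lie in Bott-Chern cohomology. Canonical sheaves are written additively. When we compare classes or divisors on bimeromorphic varieties, we pull them back to a common resolution, sometimes without saying so.

\subsection{Fibrations and their pluricanonical forms}\label{s21}

Fix a compact K\"ahler manifold $X$. A {\it fibration} is a dominant meromorphic map $f:X\dto Y$, with irreducible general fibre, onto a K\"ahler variety. Let $m=\dim Y$, and choose a modification $X_1\to X$ by a K\"ahler manifold on which $f$ becomes a holomorphic map $f_1$.

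\begin{definition}
For $U\subset Y$ open, $\cR_{Y,k}(U)$ is the space of meromorphic $k$-canonical forms on $U$ whose pullback to $f_1^{-1}(U)$ is a holomorphic section of $(\Omega^m_{X_1})^{\otimes k}$. We put
$$\cR_Y=\bigoplus_{k\geq0}\cR_{Y,k},\qquad R(f)=\bigoplus_{k\geq0}H^0(Y,\cR_{Y,k}).$$
\end{definition}

Holomorphic covariant tensors pull back and descend under proper modifications of manifolds. Hence $\cR_Y$ is independent of $X_1$, and $R(f)$ depends only on the bimeromorphic class of $f$.

Let $p:W\to Y$ be a projective resolution, and let $X'\to X_1$ be a smooth modification with a holomorphic map $f':X'\to W$ lifting $f_1$. For a prime divisor $D\subset W$, let $m_D$ be the least multiplicity in $f'^*D$ of a component which dominates $D$. The {\it orbifold base} of Campana is $(W,\Delta)$, where
$$\Delta=\sum_D\Big(1-\frac1{m_D}\Big)D .$$
We call $(W,\Delta)$ a {\it neat model over $Y$} if $\Delta$ has simple normal crossings and, for some choice of $X_1$ and $X'$, every divisor of $X'$ whose image in $W$ has codimension at least two is exceptional over $X_1$.

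Neat models exist. By Hironaka \cite{Hi} we can choose $W$ so that the main component of $X_1\times_YW$ is flat over $W$, and let $X'$ resolve this component. Flatness persists when we blow up $W$ further to make the discriminant a divisor with simple normal crossings.

The next lemma is a local form of an observation in \cite[Section 1]{Ca1}.

\begin{lemma}\label{neat}
For a neat model over $Y$ we have $\cR_{Y,k}=p_*\cO_W(kK_W+\lfloor k\Delta\rfloor)$.
\end{lemma}

\begin{proof}
Let $E\subset X'$ dominate $D\subset W$ with multiplicity $e$. At a general point of $E$ there are coordinates in which $f'$ is
\begin{equation}\label{local}
z_1=x_1^e,\quad z_2=x_2,\quad\dots,\quad z_m=x_m .
\end{equation}
A $k$-canonical form of order $a$ along $D$ therefore pulls back to a tensor of order $ea+k(e-1)$ along $E$. This is nonnegative for all such $E$ exactly when $a\geq-k(1-1/m_D)$. This proves one inclusion. Conversely, the pullback of a section of $kK_W+\lfloor k\Delta\rfloor$ over $p^{-1}(U)$ can have poles only along divisors exceptional over $X_1$. It is thus holomorphic on $f_1^{-1}(U)$ by Hartogs' theorem.
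\end{proof}

The same computation shows that $m_D$ does not depend on $X'$.

The fibration $f$ is {\it of general type} if $m>0$ and $K_W+\Delta$ is big on a neat model. In this case $Y$ is Moishezon, and its function field is generated by ratios of elements of $R(f)$ of equal degree.

\begin{theorem}[Campana \cite{Ca1}]\label{core}
The core of $X$ is either constant or of general type, and every fibration of general type on $X$ factors through it.
\end{theorem}

These two properties determine the core up to bimeromorphic equivalence.

\subsection{Complex Monge-Amp\`ere equations}\label{s22}

Let $(V,B)$ be a K\"ahler klt pair of dimension $m$, and put $V^\circ=V_{reg}\setminus\mathrm{Supp}\,B$. An {\it adapted measure} is a probability measure locally of the form $\mu=e^\phi|\sigma\wedge\overline\sigma|^{1/k}$, where $\phi$ is smooth and $\sigma$ generates $\cO_V(k(K_V+B))$. The forms $\ddc\phi$ glue to a smooth form $\chi$ in the class $K_V+B$, and every smooth representative of this class arises in this way. On a log resolution, $\mu$ has an $L^p$ density for some $p>1$.

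\begin{theorem}\label{elliptic}
For every K\"ahler form $\eta$ on $V$ there is a bounded $\eta$-psh function $\psi$, smooth on $V^\circ$, with
$$(\eta+\ddc\psi)^m=\Big(\int_V\eta^m\Big)\mu,\qquad\sup_V\psi=0 .$$
If $\Theta$ is a fixed K\"ahler form, then $\|\psi\|_{L^\infty}$ is bounded uniformly over all $\eta\leq\Theta$.
\end{theorem}

Existence is due to \cite{EGZ1}, and smoothness is proved in \cite[Appendix B]{BBEGZ}. The uniform bound follows from \cite[Theorem A]{GL}, because all $\eta$-psh functions are $\Theta$-psh.

\subsection{Minimal models}\label{s23}

We use the terminology of \cite{HX} for generalized pairs and strongly $\Q$-factorial varieties. The first result is the analytic version of a theorem of \cite{BCHM}.

\begin{theorem}[\cite{Fu,DHP}]\label{fg}
Let $(W,\Delta)$ be klt and let $p:W\to Y$ be a projective bimeromorphic morphism. Then $\bigoplus_kp_*\cO_W(kK_W+\lfloor k\Delta\rfloor)$ is locally finitely generated. Its relative Proj $V$, with the transform $B$ of $\Delta$, is the log canonical model over $Y$. That is, $W\dto V$ is bimeromorphic and extracts no divisors, $(V,B)$ is klt, $K_V+B$ is ample over $Y$, and $(K_W+\Delta)-(K_V+B)$ is effective and exceptional over $V$.
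\end{theorem}

\begin{theorem}[Hacon-Xie {\cite[Theorems 1.3--1.5 and Section 2]{HX}}]\label{hx}
Let $(V,B)$ be a K\"ahler klt pair of dimension $m$.
\begin{enumerate}
\item If $\beta$ is a K\"ahler class and $K_V+B+\beta$ is nef, then $K_V+B+\beta=g^*\gamma$, where $g:V\to Y$ is a projective surjection with connected fibres and $\gamma$ is a K\"ahler class on $Y$. The divisor $-(K_V+B)$ is $g$-ample.
\item There is a small projective modification of $V$ which is strongly $\Q$-factorial.
\item Let $V$ be strongly $\Q$-factorial and let $(V,B+\boldsymbol\beta)$ be a generalized klt pair with $B+\boldsymbol\beta_V$ big. Put $D=K_V+B+\boldsymbol\beta_V$. Every $D$-negative extremal ray is spanned by a rational curve $\Gamma$ with $-D\cdot\Gamma\leq2m$. If $\alpha$ is modified K\"ahler and $D+\alpha$ is nef, one can run a $D$-MMP with scaling of $\alpha$ which ends with a log terminal model or a Mori fibre space.
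\end{enumerate}
\end{theorem}

\begin{theorem}[{\cite[Theorem 1.1, Corollary 1.2]{HL}}; see also \cite{HW}]\label{good}
Let $(V,B)$ be a K\"ahler klt pair. If $K_V+B$ is nef, it is semi-ample. If it is pseudo-effective, there is a bimeromorphic contraction to a strongly $\Q$-factorial K\"ahler klt pair $(M,B_M)$ with $K_M+B_M$ semi-ample. The divisor $(K_V+B)-(K_M+B_M)$ is effective and exceptional over $M$, and its support contains every divisor of $V$ which is contracted.
\end{theorem}

For a pseudo-effective class $\gamma$ on $V$ and a prime divisor $D$ over $V$, let $\nu_D(\gamma)$ be the minimal multiplicity of Boucksom \cite{Bo}. Suppose that $\gamma=\alpha+F$ on a common resolution of $V$ and $V'$, where $\alpha$ is nef on $V'$ and $F$ is effective and exceptional over $V'$. Then, by \cite[Lemma A.5]{DHY},
\begin{equation}\label{nu}
\nu_D(\gamma)=\mathrm{ord}_DF\qquad\text{for all }D .
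\end{equation}

\section{Monge-Amp\`ere flows}\label{s3}

Throughout this section $(V,B)$ is a K\"ahler klt pair of dimension $m>0$, and $c:V\to Y$ is a bimeromorphic morphism such that $K_V+B$ is $c$-ample. The identity is allowed. Let $\theta_0$ be the pullback of a K\"ahler form on $Y$, and let $\varphi_0$ be a bounded $\theta_0$-psh function. With $\mu$ and $\chi$ as in Section \ref{s22}, put
$$\theta_t=\theta_0+t\chi,\qquad T=\sup\{t>0~|~[\theta_t]\text{ is nef}\}.$$
The class $[\theta_t]$ is K\"ahler for small $t>0$, hence for all $t\in(0,T)$.

\subsection{Monge-Amp\`ere flows with bounded initial data}\label{s31}

\begin{definition}\label{weak}
A weak K\"ahler-Ricci flow on $(V,B)$ starting with $\theta_0+\ddc\varphi_0$ is a family of positive currents $\omega(t)=\theta_t+\ddc\varphi_t$, $0<t<T$, with the following properties.
\begin{enumerate}
\item $\varphi$ is bounded on $(0,\tau]\times V$ for every $\tau<T$, and $\varphi_t\to\varphi_0$ in $L^1$ as $t\to0$.
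\item On $(0,T)\times V^\circ$, the function $\varphi$ is smooth and satisfies
\begin{equation}\label{maf}
(\theta_t+\ddc\varphi_t)^m=e^{\dot\varphi_t}\mu,\qquad\ddot\varphi_t\leq\frac mt .
\end{equation}
\end{enumerate}
\end{definition}

On $V^\circ$ such a family solves the K\"ahler-Ricci flow, and the inequality says that its scalar curvature is at least $-m/t$. Replacing $\mu$ by $e^u\mu$ replaces $\varphi_t$ by $\varphi_t-tu$ and leaves $\omega(t)$ unchanged. So for a given $\tau<T$ we may assume that $\theta_t$ is a K\"ahler form for $0<t\leq\tau$.

The function $\varphi_t-mt\log t$ is concave in $t$. Two consequences will be used repeatedly. First, $\dot\varphi$ is bounded on $J\times V^\circ$ for every compact $J\subset(0,T)$. Second,
\begin{equation}\label{lower}
\varphi_t\geq\Big(1-\frac t\tau\Big)\varphi_0+\frac t\tau\varphi_\tau+mt\log\frac t\tau,\qquad0<t\leq\tau .
\end{equation}

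\begin{lemma}\label{comp}
Let $\eta_t$, $a\leq t\leq b$, be a smooth family of K\"ahler forms on $V$. Let $w$ be bounded and smooth on $[a,b]\times V^\circ$, and let $u$ be bounded and smooth on $(a,b]\times V^\circ$. Suppose that $u_t$ and $w_t$ are $\eta_t$-psh and
$$(\eta_t+\ddc w_t)^m=e^{\dot w_t}\mu,\qquad(\eta_t+\ddc u_t)^m\geq e^{\dot u_t}\mu .$$
If $u_t$ converges in $L^1$ to an $\eta_a$-psh function $u_a$ as $t\to a$, then $u-w\leq\sup_{V^\circ}(u_a-w_a)$.
\end{lemma}

We call such a $u$ a subsolution.

\begin{proof}
Choose a K\"ahler form $\eta$ with $2\eta\leq\eta_t$, and let $\psi$ be given by Theorem \ref{elliptic}. Let $\rho\leq0$ be an $\eta$-psh function which is smooth on $V^\circ$ and tends to $-\infty$ at $V\setminus V^\circ$. Then $(\eta_t+\ddc(\psi+\rho))^m\geq e^{-C}\mu$. By concavity of $\log\det$,
$$u^\delta=(1-\delta)u+\delta(\psi+\rho)-(C+1)\delta(t-a)$$
is a strict subsolution. It tends to $-\infty$ uniformly at $V\setminus V^\circ$. So for $s>a$, the maximum of $u^\delta-w$ on $[s,b]\times V^\circ$ is attained at $t=s$, in a compact subset of $V^\circ$ independent of $s$. On that subset $w$ and $\psi+\rho$ are continuous. Letting $s\to a$, Hartogs' lemma gives
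$$u^\delta-w\leq\sup_{V^\circ}\big((1-\delta)u_a-w_a\big).$$
Now let $\delta\to0$.
\end{proof}

The next proposition is essentially contained in \cite{ST3,BG,GLZ}. We indicate how the present form is obtained.

\begin{proposition}\label{exist}
There is a unique weak K\"ahler-Ricci flow on $(V,B)$ starting with $\theta_0+\ddc\varphi_0$.
\end{proposition}

\begin{proof}
Fix $\tau<T$ and choose $\mu$ so that $\theta_\tau$ is K\"ahler. Pass to a log resolution which is an isomorphism over $V^\circ$, with a K\"ahler form $\vartheta$. There $\mu=\prod_i|s_i|^{2a_i}dV$ with $a_i>-1$. Replace $\mu$ by $\mu_j=\prod_i(|s_i|^2+1/j)^{a_i}dV$, replace $\theta_t$ by $\theta_t+\vartheta/j$, and replace $\varphi_0$ by smooth K\"ahler potentials decreasing to it. Let $\varphi^j$ be the smooth solution of the resulting equation on $[0,\tau]$.

The a priori estimates of Song-Tian \cite[Section 3]{ST3}, in the K\"ahler form given in \cite[Section 4.4]{BG}, depend on the initial potential only through its supremum norm. They bound $\varphi^j$ uniformly in $L^\infty$, and in $C^k$ on compact subsets of $(0,\tau)\times V^\circ$. Let $\varphi$ be a subsequential limit. Differentiating the equation twice gives
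$$\Big(\frac\partial{\partial t}-\Delta\Big)\ddot\varphi^j=-|\dot\omega^j|^2\leq-\frac1m(\ddot\varphi^j)^2,$$
so $\ddot\varphi^j\leq m/t$. Thus (\ref{lower}) holds for $\varphi^j$, and $\varphi_t\geq\varphi_0-Ct(1+|\log t|)$. By Jensen's inequality $\frac d{dt}\int\varphi^j_t\mu_j\leq C$, so $\int\varphi_t\mu\leq\int\varphi_0\mu+Ct$. Together these give $\varphi_t\to\varphi_0$ in $L^1$.

Let $\varphi$ and $\varphi'$ be two solutions. For $0\leq t\leq\tau/2$ and $0<\delta<1$ we have
$$\theta_{t+\delta\tau/2}=(1-\delta)\theta_t+\delta\theta_{t+\tau/2}.$$
Apply Lemma \ref{comp} to these forms, with $w_t=\varphi'_{t+\delta\tau/2}$ and $u_t=(1-\delta)\varphi_t+\delta\varphi'_{t+\tau/2}$. By (\ref{lower}) for $\varphi'$, we have $\sup(u_0-w_0)\leq C\delta(1+|\log\delta|)$. Letting $\delta\to0$ gives $\varphi\leq\varphi'$ for $t\leq\tau/2$, and equality follows by symmetry. Lemma \ref{comp} extends the equality to later times. In particular the solutions for different $\tau$ glue.
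\end{proof}

To study the other end of the time interval, we move the origin of time slightly forward. So for the rest of this section $\theta_0$ is a K\"ahler form on $V$, and $\varphi$ is smooth on $[0,T)\times V^\circ$. The inequality in (\ref{maf}) is preserved.

\subsection{The limit at a finite singular time}\label{s32}

Suppose that $T<\infty$. By Theorem \ref{hx}, $[\theta_T]=g^*[\theta']$ for a projective morphism $g:V\to Y'$ with connected fibres and a K\"ahler form $\theta'$ on $Y'$. We allow $\dim Y'<m$.

\begin{proposition}\label{finite}
As $t\to T$, the currents $\omega(t)$ converge to $g^*\omega_{Y'}$, where $\omega_{Y'}\in[\theta']$ is a positive current with bounded potentials.
\end{proposition}

\begin{proof}
Choose $\mu$ so that $\theta_T=g^*\theta'$. Then $\theta_t\geq(1-t/T)\theta_0$. Let $\psi$ be given by Theorem \ref{elliptic} for $\eta=\theta_0$. For large $C$, the function
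$$u_t=\Big(1-\frac tT\Big)\psi+m\int_0^t\log\Big(1-\frac sT\Big)ds-Ct$$
is a subsolution, and it is bounded on $[0,T)$. By Lemma \ref{comp}, $\varphi$ is bounded below on $[0,T)\times V$.

Since $\dot\varphi_{T/2}$ is bounded and $\ddot\varphi\leq m/t$, we have $\dot\varphi\leq C'$ for $t\geq T/2$. Hence $\varphi_t-C't$ decreases, and $\varphi_t$ converges to a bounded $g^*\theta'$-psh function $\varphi_T$. This function is constant on the fibres of $g$, which are compact and connected. It defines a bounded $\theta'$-psh function on a dense Zariski open subset of $Y'$, which extends to $Y'$ by normality. The pullback of the extension agrees with $\varphi_T$ almost everywhere.
\end{proof}

\subsection{The limit at infinite time}\label{s33}

Suppose that $K_V+B$ is semi-ample, so that $T=\infty$. Let $h:V\to Z$ be the associated fibration and put $\kappa=\dim Z$. For divisible $k$, take a basis $s_i$ of $H^0(V,k(K_V+B))$, and let $\mu$ be the normalization of $(\sum_i|s_i\wedge\overline{s_i}|)^{1/k}$. Then $\chi=h^*\chi_Z$, where $\chi_Z$ is a multiple of a Fubini-Study form. If $\kappa=0$ we put $\omega_{can}=0$.

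Let $\kappa>0$. Under a surjective map of compact manifolds, the direct image of a smooth volume form has an $L^{1+\epsilon}$ density (see \cite{ST2,EGZ2}). By H\"older's inequality, $\nu=h_*\mu$ therefore has an $L^p$ density on a resolution of $Z$, for some $p>1$. Let $F$ be a general fibre of $h$ and put $b=\binom m\kappa\int_F\theta_0^{m-\kappa}$. By \cite{EGZ1} there is a unique bounded $\chi_Z$-psh solution of
\begin{equation}\label{can}
b\,(\chi_Z+\ddc\psi_\infty)^\kappa=e^{\psi_\infty}\nu .
\end{equation}
The current $\omega_{can}=\chi_Z+\ddc\psi_\infty$ is the canonical current of Song-Tian \cite{ST2}. It does not depend on $b$, $k$ or the basis. If $\kappa=m$, it is the K\"ahler-Einstein current of the log canonical model $(Z,h_*B)$.

For $B=0$ the following result goes back to \cite{ST2} in the smooth case and \cite{EGZ2} for canonical singularities. We need it for pairs, and we give a proof that does not use the Ricci-flat metrics on the fibres.

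\begin{proposition}\label{infinite}
As $t\to\infty$, the currents $\omega(t)/t$ converge to $h^*\omega_{can}$.
\end{proposition}

\begin{proof}
If $\kappa=0$, the mass of $\omega(t)/t$ tends to zero. Assume $\kappa>0$.

\medskip\noindent{\it Step 1.} We claim that
\begin{equation}\label{growth}
|\varphi_t-\kappa t\log t|\leq Ct\qquad\text{for }t\geq1 .
\end{equation}
Put $v_t=\int_V\theta_t^m$, so that $\log v_t=\kappa\log t+O(1)$. Let $\psi_t$ be given by Theorem \ref{elliptic} for $\eta=\theta_t$. Since $\theta_t/t\leq\theta_1$, we have $-Ct\leq\psi_t\leq0$.

For $0\leq s\leq t$, the function $\varphi_s$ is a subsolution for the constant family $\theta_t$, and $\psi_t+s\log v_t$ is a solution. Lemma \ref{comp} gives the upper bound. For $t\geq2$ and $t/2\leq s\leq t$, the function $\psi_{t/2}+(s-t/2)\log v_{t/2}$ is a subsolution for the family $\theta_s$. Hence
$$\inf\varphi_t\geq\inf\varphi_{t/2}+\frac t2\log v_{t/2}-Ct .$$
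So $e(t)=\kappa t\log t-\inf\varphi_t$ satisfies $e(t)\leq e(t/2)+Ct$. Iterating gives the lower bound.

\medskip\noindent{\it Step 2.} For $\lambda\geq1$ put
$$\varphi^\lambda_t=\lambda^{-1}\varphi_{\lambda t}-\kappa t\log\lambda,\qquad
\omega^\lambda_t=\lambda^{-1}\omega(\lambda t)=\lambda^{-1}\theta_0+t\chi+\ddc\varphi^\lambda_t .$$
For $t\geq1/\lambda$ we have
\begin{equation}\label{scaled}
\lambda^{m-\kappa}(\omega^\lambda_t)^m=e^{\dot\varphi^\lambda_t}\mu,\qquad
|\varphi^\lambda_t-\kappa t\log t|\leq Ct,\qquad\ddot\varphi^\lambda_t\leq\frac mt .
\end{equation}
Thus $\varphi^\lambda$ and $\dot\varphi^\lambda$ are uniformly bounded on compact time intervals in $(0,\infty)$. Any sequence $\lambda\to\infty$ has a subsequence along which $\varphi^\lambda_t$ converges in $L^1$ for every $t>0$. The limit is $t\chi$-psh, so it equals $h^*\Phi_t$ for a bounded $t\chi_Z$-psh function $\Phi_t$. The bounds in (\ref{scaled}) pass to $\Phi$, the last one as semi-concavity in $t$.

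Passing to a further subsequence, we may assume that for almost every point of $V$ the convergence holds at all rational $t$, and hence at all $t$. By semi-concavity, $\dot\varphi^\lambda\to h^*\dot\Phi$ almost everywhere. Consequently, for almost every $t$,
\begin{equation}\label{rhs}
h_*\big(e^{\dot\varphi^\lambda_t}\mu\big)\longrightarrow e^{\dot\Phi_t}\nu .
\end{equation}

\medskip\noindent{\it Step 3.} Fix $t$. Write $u=\varphi^\lambda_t-h^*\Phi_t$ and $P=t\chi_Z+\ddc\Phi_t$. Put $\hat\omega=\lambda^{-1}\theta_0+h^*P$, so that $\omega^\lambda_t=\hat\omega+\ddc u$. All potentials are bounded, and we compute on a resolution of $V$. Since $(h^*P)^j=0$ for $j>\kappa$,
$$\lambda^{m-\kappa}\hat\omega^m\leq(\theta_0+h^*P)^m,\qquad
h_*(\lambda^{m-\kappa}\hat\omega^m)\longrightarrow bP^\kappa .$$
Let $S=\lambda^{m-\kappa}\sum_{j=0}^{m-1}(\omega^\lambda_t)^j\wedge\hat\omega^{m-1-j}$. Integration by parts gives
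$$\int du\wedge d^cu\wedge S=\lambda^{m-\kappa}\int u\,\big(\hat\omega^m-(\omega^\lambda_t)^m\big)
\leq\int\max(u,0)\,(\theta_0+h^*P)^m+C\int|u|\,\mu .$$
The right side tends to zero. Indeed $u$ is uniformly bounded, $u\to0$ almost everywhere, and $\limsup u\leq0$ everywhere by the sub-mean value inequality.

If $\xi$ is the pullback of a smooth function on $Z$, then $d\xi\wedge d^c\xi\leq C\chi$. Moreover $\int\chi\wedge S$ is bounded independently of $\lambda$, because $\chi^{\kappa+1}=0$. By the Cauchy-Schwarz inequality,
$$\Big|\lambda^{m-\kappa}\int\xi\,\big((\omega^\lambda_t)^m-\hat\omega^m\big)\Big|
=\Big|\int d\xi\wedge d^cu\wedge S\Big|\longrightarrow0 .$$
Together with (\ref{scaled}) and (\ref{rhs}), this proves that $b(t\chi_Z+\ddc\Phi_t)^\kappa=e^{\dot\Phi_t}\nu$ for almost every $t$.

\medskip\noindent{\it Step 4.} The function $\phi_s=e^{-s}\Phi_{e^s}-\kappa(s-1)$ is bounded on $\mathbf R\times Z$. It is locally uniformly Lipschitz and semi-concave in $s$, and it is a pluripotential solution of
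$$b\,(\chi_Z+\ddc\phi_s)^\kappa=e^{\dot\phi_s+\phi_s}\nu .$$
So are the functions $\psi_\infty\pm Ce^{s_0-s}$. By the comparison principle \cite[Theorem B]{GLZ}, applied on a resolution of $Z$, two such solutions which are ordered at time $s_0$ remain ordered. Hence $|\phi_s-\psi_\infty|\leq Ce^{s_0-s}$ for $s\geq s_0$, with $C$ independent of $s_0$. Letting $s_0\to-\infty$ gives $\phi_s=\psi_\infty$. Thus every subsequential limit of $\omega^\lambda_1=\omega(\lambda)/\lambda$ is $h^*\omega_{can}$.
\end{proof}

\section{K\"ahler-Ricci flow with surgery}\label{s4}

\subsection{The transverse modification}\label{s41}

\begin{definition}
Let $f:X\dto Y$ be a fibration and let $(W,\Delta)$ be a neat model over $Y$. The transverse modification $c:(V,B)\to Y$ is the log canonical model of $(W,\Delta)$ over $Y$.
\end{definition}

It exists by Theorem \ref{fg}, and $V$ is K\"ahler because it is projective over $Y$.

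\begin{lemma}\label{modif}
The pair $(V,B)$ does not depend on the neat model. It has the following properties.
\begin{enumerate}
\item If $q:(W,\Delta)\to V$ is a neat model over $V$, then
\begin{equation}\label{discrep}
K_W+\Delta=q^*(K_V+B)+E,
\end{equation}
where $E$ is effective and $q$-exceptional.
\item If $g:V\to Y'$ is a projective bimeromorphic morphism onto a K\"ahler variety, then the transverse modification of $Y'$ is the log canonical model of $(V,B)$ over $Y'$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{neat}, $V=\mathrm{Projan}_Y\cR_Y$. For divisible $k$, the sheaf $\cO_V(k(K_V+B))$ is the sheaf of meromorphic $k$-canonical forms generated by $\cR_{Y,k}$. So the pair is intrinsic.

A neat model over $V$ is also neat over $Y$. Hence $q$ is the map to its log canonical model over $Y$, which gives (1). It is neat over $Y'$ as well. By Lemma \ref{neat} and (\ref{discrep}), $\cR_{Y',k}=g_*\cO_V(k(K_V+B))$ for divisible $k$, which gives (2).
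\end{proof}

We now define the flow with surgery. Let $(Y_0,\omega_{Y_0})$ be an initial datum and put $T_0=0$. Suppose that $T_i$ and an initial datum $(Y_i,\omega_{Y_i})$ are given, with $\dim Y_i>0$. Let $c_i:(V_i,B_i)\to Y_i$ be the transverse modification. Proposition \ref{exist} gives a unique weak flow on $(V_i,B_i)$ which starts at time $T_i$ with $c_i^*\omega_{Y_i}$. It is defined on an interval $(T_i,T_{i+1})$.

If $T_{i+1}<\infty$, Proposition \ref{finite} gives a contraction $g_i:V_i\to Y_{i+1}$ and a current $\omega_{Y_{i+1}}$. Since $g_i$ has connected fibres, $X\dto Y_{i+1}$ is a fibration. So we have a new initial datum, and we obtain a sequence
$$Y_0\xleftarrow{~c_0~}V_0\xrightarrow{~g_0~}Y_1\xleftarrow{~c_1~}V_1\xrightarrow{~g_1~}Y_2\longleftarrow\cdots .$$
The varieties and the times depend only on the initial fibration and the class of $\omega_{Y_0}$. For $T_i<t<T_{i+1}$ we write $(V_t,B_t)=(V_i,B_i)$ and $\alpha_t=[\omega(t)]$.

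\subsection{Finiteness of the singular times}\label{s42}

The dimension drops at most $n$ times. It therefore suffices to consider a string of surgeries in which every $g_i$ is bimeromorphic. Renumber so that the string starts with $(V_0,B_0)$, and move the origin of time so that $\beta=\alpha_0$ is K\"ahler on $V_0$. Put
$$\gamma_t=\beta+t(K_{V_0}+B_0).$$

\begin{lemma}\label{corner}
For $T_i<t<T_{i+1}$ we have $\gamma_t=\alpha_t+F_t$, where $F_t$ is effective and exceptional over $V_i$. For each $i\geq1$ there is a divisor $D$ over $V_0$ such that $t\mapsto\nu_D(\gamma_t)$ is not differentiable at $T_i$.
\end{lemma}

\begin{proof}
Put $G_j=(K_{V_{j-1}}+B_{j-1})-(K_{V_j}+B_j)$. By Lemma \ref{modif} and Theorem \ref{fg}, the map $V_{j-1}\dto V_j$ extracts no divisors, and $G_j$ is effective and exceptional over $V_j$. It is therefore exceptional over $V_i$ for all $i\geq j$. The two limiting classes at $T_j$ are pullbacks of the same class on $Y_j$. Hence
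$$F_t=\sum_{j=1}^i(t-T_j)G_j .$$
The morphism $g_{i-1}$ is not an isomorphism, since the limiting class is not K\"ahler. So it contracts a curve on which $K_{V_{i-1}}+B_{i-1}$ is negative. As $K_{V_i}+B_i$ is nef over $Y_i$, we have $G_i\neq0$. By (\ref{nu}), any component $D$ of $G_i$ has the required property.
\end{proof}

The pairs in the string need not be $\Q$-factorial, and the contractions need not be extremal. We therefore compare them with an auxiliary minimal model program. The second part of the next proof follows a known argument; compare \cite[Lemma 4.1]{HL}.

\begin{proposition}\label{term}
Every bounded interval contains finitely many of the times $T_i$. Granting Theorem \ref{good}, there are finitely many in all.
\end{proposition}

\begin{proof}
Let $(\tilde V,\tilde B)\to(V_0,B_0)$ be a small strongly $\Q$-factorial modification. The class $\beta$ is nef and big on $\tilde V$. It is also modified K\"ahler there. Indeed, on a resolution which dominates $\tilde V$ and is obtained by blowing up over a subset of $V_0$ of codimension at least two, the class $\beta-\epsilon E$ is K\"ahler for a suitable exceptional divisor $E$.

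Fix $\tau<\infty$. By Theorem \ref{hx} we can run a terminating $(K_{\tilde V}+\tilde B+\beta/\tau)$-MMP with scaling of a large multiple of $\beta$. This covers $\{t\in[0,\tau]~|~\gamma_t\text{ is big}\}$ by finitely many closed intervals. On each of them $\gamma_t$ is the sum of a nef class on a fixed model and an effective exceptional divisor which is affine in $t$. By (\ref{nu}), all the functions $\nu_D(\gamma_t)$ are affine on each interval. The class $\gamma_t$ is big near each $T_i$, so Lemma \ref{corner} shows that any $T_i<\tau$ is an endpoint of one of the intervals. This proves the first assertion.

Suppose now that $T_i\to\infty$. Then all the $\gamma_t$ are big, so $K_{\tilde V}+\tilde B$ is pseudo-effective. Let $(M,B_M)$ be the model of $(\tilde V,\tilde B)$ given by Theorem \ref{good}. Write $r(K_M+B_M)\sim h^*A$, where $h:M\to Z$ is a morphism and $A$ is an ample Cartier divisor. Let $\boldsymbol\beta$ be the nef b-class defined by $\beta$. Then
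$$K_{\tilde V}+\tilde B=K_M+B_M+F^K,\qquad\boldsymbol\beta_M=\beta+F^\beta,$$
where $F^K$ and $F^\beta$ are exceptional over $M$. The divisor $F^K$ is effective, and it is positive along every divisor of $\tilde V$ contracted in $M$.

For small $\epsilon>0$ the generalized pair $(M,B_M+\epsilon\boldsymbol\beta)$ is klt. With $m=\dim M$, run an MMP with K\"ahler scaling for the big class
$$K_M+B_M+\epsilon\boldsymbol\beta_M+(2m+1)h^*A .$$
By the length bound in Theorem \ref{hx}, every step is over $Z$. It is therefore crepant for $K_M+B_M$. The program ends with a model $M'$, and $\boldsymbol\beta_M=\boldsymbol\beta_{M'}+F'$ with $F'$ effective and exceptional over $M'$. On $M'$ both the displayed class and $K_{M'}+B_{M'}$ are nef. So $\gamma'_t=\boldsymbol\beta_{M'}+t(K_{M'}+B_{M'})$ is nef for large $t$, and
$$\gamma_t=\gamma'_t+F'_t,\qquad F'_t=tF^K-F^\beta+F' .$$
The divisor $F'_t$ is exceptional over $M'$. For large $t$ its direct image on $\tilde V$ is effective and $-F'_t$ is nef over $\tilde V$. By the negativity lemma, $F'_t\geq0$. By (\ref{nu}), all the functions $\nu_D(\gamma_t)$ are affine on one interval $[t_0,\infty)$. This contradicts Lemma \ref{corner}.
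\end{proof}

\begin{proof}[Proof of Theorems A.1 and A.2]
Every step of the construction in Section \ref{s41} is uniquely determined, and by Proposition \ref{term} there are finitely many steps. The construction stops only if some $Y_i$ is a point or some $T_{i+1}$ is infinite. This proves Theorem A.1.

In the second case $K_V+B$ is nef on the last pair, hence semi-ample by Theorem \ref{good}. The convergence is Proposition \ref{infinite}. Let $f:X\dto V$ be the induced fibration. By Lemma \ref{neat} and (\ref{discrep}), the space $H^0(V,k(K_V+B))$ is the degree $k$ part of $R(f)$ for divisible $k$. So $Z$, $\chi_Z$ and $\nu$ in (\ref{can}) are determined by the bimeromorphic class of $f$ and a basis of this space. Hence $(Z,\omega_{can})$ depends only on that class.
\end{proof}

\section{Extinction and the core}\label{s5}

\subsection{Finite time extinction}\label{s51}

In this subsection the flow starts with $(X,\omega_0)$, and we consider only its first round.

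\begin{lemma}\label{rc}
The general fibres of $X\dto Y_i$ are rationally connected. Moreover $B_i=0$, and $V_i$ has canonical singularities.
\end{lemma}

\begin{proof}
The maps $g_i$ are projective, and the indeterminacy of a bimeromorphic map can be resolved by blowing up. By induction, $X\dto Y_i$ has a model which is a projective morphism of manifolds.

A general fibre of $g_i$, with the restricted boundary, is a point or a klt log Fano pair. It is therefore rationally connected \cite{Zh}. By Graber-Harris-Starr \cite{GHS}, a projective manifold is rationally connected if it maps onto a rationally connected variety with rationally connected general fibres. The first assertion follows by induction.

Let $(W,\Delta)$ be a neat model over $V_i$. To compute $m_D$ we may take $X'\to W$ projective. Restrict this family to a general small disc transverse to $D$. Its generic fibre is smooth, projective and rationally connected, so it has a point over $\mathbf C((z))$. This is a consequence of \cite{GHS}; see \cite[Section 7]{CT}. The corresponding formal section meets a component of multiplicity one, so $m_D=1$. Hence $\Delta=0$, and (\ref{discrep}) gives the second assertion.
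\end{proof}

\begin{proof}[Proof of Theorem B.1]
If the flow becomes extinct, then $X$ is rationally connected by Lemma \ref{rc}.

Conversely, let $C:\mathbf{CP}^1\to X$ be very free, and suppose that the flow exists on $[0,\tau)$ with $\tau<\infty$. Only finitely many $V_i$ occur before time $\tau$. Choose resolutions $W_i\to V_i$. After a general deformation of $C$, which does not change its area, we may assume that $C$ passes through a general point of $X$ and avoids the indeterminacy loci of the maps $X\dto W_i$. These loci have codimension at least two. Let $C_i:\mathbf{CP}^1\to W_i$ be the induced curves, and put
$$a(t)=\alpha_t\cdot C_i\qquad\text{for }T_i<t<T_{i+1}.$$
Then $a\geq0$ and $a(0)=\int_C\omega_0$. The function $a$ extends continuously across each $T_i$, because both limiting classes are pulled back from the same class on $Y_i$.

The map $C^*T_X\to C_i^*T_{W_i}$ is generically surjective, so $C_i^*T_{W_i}$ is ample. In particular $C_i$ is not constant. Its differential is a nonzero map $\cO(2)\to C_i^*T_{W_i}$, so one summand has degree at least two. Hence $-K_{W_i}\cdot C_i\geq\dim V_i+1$. Since $V_i$ is canonical and $C_i$ does not lie in the exceptional locus,
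$$a'(t)=K_{V_i}\cdot C_i\leq K_{W_i}\cdot C_i\leq-(\dim V_i+1).$$
Thus $\int_0^\tau(\dim V_t+1)\,dt\leq\int_C\omega_0$. So $\tau$ is bounded, the flow becomes extinct, and (\ref{extinct}) holds. On $\mathbf{CP}^n$, if a line has area $a$, then $T=a/(n+1)$, which gives equality.

If the flow does not become extinct, its last variety $V$ is canonical with $K_V$ nef. So $V$ is not uniruled. The general fibres of $X\dto V$ are rationally connected, so this map is the maximal rationally connected quotient. Its bimeromorphic class does not depend on $\omega_0$, and Theorem A.2 completes the proof.
\end{proof}

\subsection{The base must be modified}\label{s52}

\begin{proof}[Proof of Proposition B.2]
Let $\zeta=e^{2\pi\sqrt{-1}/3}$ and $A=(\mathbf C/\mathbf Z[\zeta])^2$. Let $G=\mathbf Z/3$ act on $A$ by multiplication by $\zeta$, and on $\mathbf{CP}^2$ by $\mathrm{diag}(1,\zeta,\zeta^2)$. Consider
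$$g:V=(\mathbf{CP}^2\times A)/G\longrightarrow Y=A/G .$$
The surface $Y$ has nine singular points of type $\frac13(1,1)$, and $K_Y\sim_\Q0$. On its minimal resolution $\tilde Y$ we have $K_{\tilde Y}\sim_\Q-\frac13\sum_{j=1}^9C_j$, where the $C_j$ are the exceptional curves. Also $A$ has no nonzero invariant holomorphic one-form. So $\tilde Y$ is rational by Castelnuovo's criterion. Over $Y_{reg}$, the variety $V$ is the projectivization of the vector bundle $(\mathbf C^3\times A)/G$. Hence $V$ is rational.

The singular points of $V$ have type $\frac13(1,2,1,1)$. The two nontrivial elements of $G$ have ages $5/3$ and $7/3$, so $V$ is terminal. Choose a projective resolution $\pi:X\to V$ with an effective exceptional divisor $F$ such that $-F$ is $\pi$-ample. Then $K_X=\pi^*K_V+E$, where $E$ is positive along every exceptional divisor.

If $H$ is ample on $Y$, then $g^*H-(1-t)K_V$ is ample for $t<1$, as one sees on $\mathbf{CP}^2\times A$. Take $\omega_0$ in the class $\pi^*(g^*H-K_V)-\epsilon F$, where $\epsilon>0$ is rational and so small that this class is K\"ahler and $2\epsilon F\leq E$. Then
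$$[\omega_0]+tK_X=\pi^*\big(g^*H-(1-t)K_V\big)+(tE-\epsilon F).$$
This class is big for $1/2\leq t<1$, and by convexity for $0\leq t<1$. So the flow does not collapse before time $1$. For $t<1$ close to $1$, Lemma \ref{corner} and (\ref{nu}) show that the K\"ahler classes $\alpha_t$ and $g^*H-(1-t)K_V$ have the same pullback to a common resolution. Hence $V_t=V$, and the flow collapses onto $Y$ at time $1$.

Since $K_Y\sim_\Q0$, the weak flow on $Y$ stays in the class $H$ and exists for all time by Proposition \ref{exist}.
\end{proof}

The flow on $Y$ converges to a flat orbifold metric by \cite[Theorem D]{GLZ}. The transverse modification of $Y$ is $\tilde Y$, on which the flow goes on to extinction. The nine curves $C_j$ emerge from the singular points with areas growing linearly in time, as on the expanding solitons of Feldman-Ilmanen-Knopf \cite{FIK}.

\subsection{Convergence to the core}\label{s53}

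It remains to show that no collapse, at finite or infinite time, loses a fibration of general type. We use a Bochner argument in the manner of Enoki \cite{En} and Guenancia \cite{Gu}.

\begin{proposition}\label{survive}
Let $(V,B)$ be a transverse modification, and let $h:V\to Z$ be a surjective morphism with connected fibres. Suppose that, on a general fibre, the class $-(K_V+B)$ is K\"ahler or zero. If a fibration of general type $g:X\dto S$ factors through $V$, then it factors through $Z$.
\end{proposition}

\begin{proof}
Let $q:(W,\Delta)\to V$ be a neat model over $V$. The divisor $\Delta$ has simple normal crossings and coefficients $1-1/m_i$. It therefore defines a compact K\"ahler orbifold $\mathcal W$, with charts $z_i=w_i^{m_i}$ and canonical class $K_W+\Delta$.

Let $s_0,s_1\in R(g)$ be nonzero and of the same degree. Their pullbacks $\sigma_0,\sigma_1$ are meromorphic sections of some $(\Omega^1_W)^{\otimes N}$, and they become holomorphic on $X'$. Given a prime divisor $D\subset W$, take a component of $f'^*D$ which dominates $D$ and has multiplicity $m_D$. By (\ref{local}), near its general point $f'$ is a submersion onto the orbifold chart. So $\sigma_0$ and $\sigma_1$ are holomorphic on $\mathcal W$ outside codimension two, and hence everywhere.

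The ratios $s_1/s_0$ generate the function field of $S$. It therefore suffices to show that $\phi=\sigma_1/\sigma_0$ is constant on a general fibre $\mathcal F$ of $\mathcal W\to Z$. Suppose that it is not, and put $d=\dim\mathcal F$.

Let $x\in\mathcal F$ be a general point, and let $D$ be the component through $x$ of $\{\phi=\phi(x)\}$. The tensor $\sigma_1-\phi(x)\sigma_0$ vanishes along $D$ but not on all of $\mathcal F$. The fibre $\mathcal F$ is a suborbifold with trivial conormal bundle. So $(\Omega^1_{\mathcal W})^{\otimes N}|_{\mathcal F}$ has a filtration whose graded pieces are direct sums of bundles $(\Omega^1_{\mathcal F})^{\otimes j}$ with $j\leq N$. A leading component of our tensor is a nonzero holomorphic section $\tau$ of some $(\Omega^1_{\mathcal F})^{\otimes j}$ which vanishes along $D$.

Let $\alpha$ be the pullback to $\mathcal F$ of a K\"ahler form on $V$, and let $\vartheta$ be an orbifold K\"ahler form on $\mathcal F$. By (\ref{discrep}) and the hypothesis,
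$$c_1(\mathcal F)=[\xi]-\sum_ia_iE_i,$$
where $\xi$ is a smooth semi-positive form and $a_i>0$. Since the fibre is general, each $E_i$ has image of codimension at least two in the corresponding fibre of $h$. Since $x$ is general, $D$ is not contracted. Thus
\begin{equation}\label{degrees}
E_i\cdot[\alpha]^{d-1}=0,\qquad D\cdot[\alpha]^{d-1}>0 .
\end{equation}

Let $e_i$ be a defining section of $E_i$, with a hermitian norm of curvature $\Theta_i$. Let $\Omega$ be a smooth orbifold volume form with $Ric(\Omega)=\xi-\sum a_i\Theta_i$. For $\epsilon,\delta\in(0,1)$, Yau's theorem \cite{Y}, whose proof applies to orbifolds without change, gives a K\"ahler metric $\omega\in[\alpha+\epsilon\vartheta]$ with
$$\omega^d=c_{\epsilon,\delta}\prod_i(|e_i|^2+\delta)^{a_i}\,\Omega .$$
For fixed $\epsilon$, the logarithm of the density is bounded above and its complex Hessian is bounded below, uniformly in $\delta$. Yau's estimates then give $\omega\leq C_\epsilon\vartheta$, independently of $\delta$. We have
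$$\Theta_i+\ddc\log(|e_i|^2+\delta)\geq\frac\delta{|e_i|^2+\delta}\,\Theta_i .$$
So, for a fixed large $C$, the form
$$\gamma=\sum_ia_i\big(\Theta_i+\ddc\log(|e_i|^2+\delta)\big)+C\sum_i\frac\delta{|e_i|^2+\delta}\,\vartheta$$
is semi-positive, and $Ric(\omega)\geq-\gamma$.

The Bochner formula gives $\Delta_\omega\log|\tau|^2\geq-j\,tr_\omega\gamma$ where $\tau\neq0$. Together with the Poincar\'e-Lelong formula, this yields
$$\ddc\log|\tau|^2\wedge\omega^{d-1}\geq[D]\wedge\omega^{d-1}-j\,\gamma\wedge\omega^{d-1}.$$
Integrating over $\mathcal F$, we obtain
$$D\cdot[\alpha+\epsilon\vartheta]^{d-1}\leq j\sum_ia_iE_i\cdot[\alpha+\epsilon\vartheta]^{d-1}
+C'_\epsilon\sum_i\int_{\mathcal F}\frac\delta{|e_i|^2+\delta}\,\vartheta^d .$$
Let $\delta\to0$ and then $\epsilon\to0$. The result contradicts (\ref{degrees}).
\end{proof}

\begin{proof}[Proof of Theorem C.1]
Each new round starts in positive dimension, smaller than that of the previous round. So there are at most $n$ rounds. Let $f_\infty:X\dto Z$ be the final fibration. Either $Z$ is a point, or $K_V+B$ is big on the last pair and $Z$ is its log canonical model. In the second case (\ref{discrep}) shows that $f_\infty$ is of general type, and that $Z$ is also the log canonical model of its orbifold base.

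Let $g$ be any fibration of general type on $X$. It factors through $Y_0=X$, and bimeromorphic surgeries preserve such a factorization. At a finite time collapse, a K\"ahler class plus a positive multiple of $K_V+B$ is pulled back from the base. So $-(K_V+B)$ is K\"ahler on the fibres. At an infinite time collapse it is zero on the fibres. By Proposition \ref{survive} and induction, $g$ factors through $f_\infty$.

Thus $f_\infty$ has the two properties of Theorem \ref{core}, and it is the core. It is constant exactly when $X$ has no fibration of general type. If it is not constant, Proposition \ref{infinite} with $\kappa=m$ gives convergence to the K\"ahler-Einstein current.
\end{proof}

\section{The analytic Minimal Model Program after collapsing}\label{s6}

\subsection{Surfaces}

A rational surface becomes extinct in the first round. A surface ruled over a curve of positive genus collapses onto that curve and continues as the Ricci flow of the curve. A surface of Kodaira dimension zero ends at a point after rescaling, and a surface of general type ends at its canonical model.

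Only Kodaira dimension one needs a second round. The first round ends with the twisted K\"ahler-Einstein metric of \cite{ST1} on the base $\Sigma$ of the elliptic fibration. If the multiple fibres lie over the points $p_i$ and have multiplicities $m_i$, the transverse modification is $(\Sigma,\sum(1-1/m_i)p_i)$. The second round is the Ricci flow of this orbifold, which has no Weil-Petersson term. It ends at the hyperbolic metric if $2g(\Sigma)-2+\sum(1-1/m_i)>0$, and at a point otherwise.

\subsection{A conjecture}

The metric conjectures of \cite[Section 6.2]{ST3} have a natural extension to the whole process.

\begin{conjecture}
At each singular time $T_i$, the metric completions of $(V_t^\circ,\omega(t))$ have the same Gromov-Hausdorff limit from the left and from the right, and this limit is homeomorphic to $Y_i$. The same holds between consecutive rounds, with $\omega(t)/t$ as $t\to\infty$ in place of the limit from the left.
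\end{conjecture}

\end{document}
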